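# Brownian Motion of a Newtonian Particle: Invariance Principle and Diffusivity Bounds in an Interacting Langevin Solvent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a particle that obeys Newton's equation, with no noise or friction of its own, in an infinite solvent of interacting Langevin particles at equilibrium. For smooth finite-range potentials, we prove that its diffusively rescaled trajectory converges to a nondegenerate Brownian motion. The result holds in every dimension and for every fixed mass, activity and positive solvent friction. No mixing of the Gibbs state is assumed beyond ergodicity. We also bound the diffusion matrix from both sides in terms of the friction. The main tool is an inequality that controls the velocity-odd part of a function in $L^{4/3}$, although the noise never acts on the velocity of the particle. Combined with time reversal, this inequality replaces the sector condition in the martingale approximation.

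## 1 Introduction

In the classical explanation of Brownian motion, a suspended particle follows the laws of mechanics, and all of its randomness comes from the surrounding fluid. Proving this picture is a long-standing problem of statistical mechanics. The obstacle is memory: the particle disturbs the fluid and later meets its own disturbance.

One approach removes the memory by a limit in the parameters. Examples include the heavy-particle limit in an ideal gas (Holley, 1971; Dürr, Goldstein & Lebowitz, 1981; Kusuoka & Liang, 2010), the low-density limit for hard spheres (Bodineau, Gallagher & Saint-Raymond, 2016), and mean-field coupling to a free gas (Bodineau & Le Bris, 2026). For the ideal gas at fixed parameters, see the survey of results and open problems by Szász and Tóth (1987).

Another approach keeps the parameters fixed and adds noise. The method of Kipnis and Varadhan (1986) then gives invariance principles for reversible systems, including interacting Brownian particles (De Masi, Ferrari, Goldstein & Wick, 1989). For particles with inertia, Papanicolaou and Varadhan (1985) treated a Langevin particle in a random potential. The work closest to ours is that of Benabou (2006), on a tagged particle among infinitely many interacting Langevin particles.

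In these stochastic models, however, the tagged particle has its own noise, and it would diffuse even without the fluid. We consider the case where only the solvent is thermostatted, so that any diffusion must be produced by the interaction. The particle's velocity then lies in the kernel of the symmetric part of the generator. Hence the $H_{-1}$ condition, on which the Kipnis–Varadhan theory and its sector-condition extensions rest (Komorowski, Landim & Olla, 2012), fails. To our knowledge, no central limit theorem has been available for such a particle in an interacting solvent.

We make three contributions.

- We prove an invariance principle with a positive definite diffusion matrix at all fixed values of the parameters. The solvent may be dense and may have several Gibbs states. See Theorem 1.
- We show that the diffusion matrix lies between constant multiples of $(\gamma+\gamma^{-1})^{-1}$ and $\gamma+\gamma^{-1}$, where $\gamma$ is the solvent friction.
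- We prove an inequality for the odd part of a function under velocity reversal, and show that it suffices for the martingale approximation. See Theorem 2 and Section 3.

Our results concern bounded potentials and $\gamma>0$. They do not settle the fully deterministic problem. Complete proofs are given in the Supplement.

**Notation.** We write $B(x,s)$ for an open ball in $\mathbb R^d$ and $B_s=B(0,s)$. A locally finite configuration of positions is denoted by $\eta$, and one of positions and velocities by $\xi$. The number of solvent particles in a set $B$ is $N(B)$. Norms $\|\cdot\|_p$ and the pairing $\langle\cdot,\cdot\rangle$ refer to the measure $\nu$ in (2). The letters $c,C$ denote positive constants that may change from line to line.

## 2 A Newtonian particle in a Langevin solvent

### 2.1 The model and review of the resolvent method

Let $d\ge1$ and $M,\gamma>0$. Let $\phi,\psi\in C_c^\infty(B_r)$, where $\psi$ is even and $\phi\not\equiv0$. The Newtonian particle $(X,V)$, called the tracer, and the solvent particles $(x_j,v_j)$ satisfy
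$$
\begin{aligned}
dX&=V\,dt,\qquad M\,dV=\sum_j\nabla\phi(x_j-X)\,dt,\\
dx_j&=v_j\,dt,\qquad dv_j=-\Big(\nabla\phi(x_j-X)+\sum_{k\ne j}\nabla\psi(x_j-x_k)+\gamma v_j\Big)dt+\sqrt{2\gamma}\,dW_j .
\end{aligned}\tag{1}
$$
Here the $W_j$ are independent Brownian motions. The temperature and the solvent mass are set to one by scaling.

**Assumption 1.** The measure $\mu$ is a Gibbs measure for the pair potential $\psi$ at activity $z>0$. It is invariant and ergodic under translations, and $E_\mu e^{sN(B_1)}<\infty$ for every $s>0$.

Such measures exist at every activity when $\psi$ is superstable (Ruelle, 1970). For $\psi=0$, the Poisson process is an example.

Let $\bar\mu$ be $\mu$ with independent standard Gaussian velocities attached. Put
$$
\Phi(\eta)=\sum_{y\in\eta}\phi(y),\qquad U(y|\eta)=\phi(y)+\sum_{x\in\eta}\psi(y-x).
$$
The state seen from the tracer is $\omega=(V,\xi)$, where $\xi=\{(y_j,v_j)\}$ and $y_j=x_j-X$. Its equilibrium law is the probability measure
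$$
\nu(dV\,d\xi)\ \propto\ e^{-M|V|^2/2-\Phi(\eta)}\,dV\,\bar\mu(d\xi).\tag{2}
$$
We use the Gibbs property both through conditional laws in bounded sets and through the equivalent identity of Nguyen and Zessin (1979). For $\nu$ and $g\ge0$, the latter reads
$$
E_\nu\sum_{y\in\eta}g(y,\eta\setminus y)=z\,E_\nu\int g(y,\eta)e^{-U(y|\eta)}\,dy.\tag{3}
$$

Set $\kappa=1/(d+3)$. A solution of (1) on $[0,T]$ is called *tame* if, for some $C$, its initial configuration satisfies $N(B(x,1))\le C(1+|x|)^\kappa$ for all $x$, and
$$
\sup_{t\le T}|x_j(t)-x_j(0)|\le C(1+|x_j(0)|)^\kappa\quad\text{for all }j.
$$
An initial state is *regular* if, almost surely, (1) has a solution that is tame on every bounded interval. Let $R$ reverse all velocities, and write $Ru=u\circ R$.

**Proposition 1.** *For a given initial state and noise, (1) has at most one tame solution on $[0,T]$. With $X_0=0$, $\nu$-almost every state is regular. Started from $\nu$, the process $\omega_t$ is stationary and Markov. Its semigroup is strongly continuous on $L^p(\nu)$ for $1\le p<\infty$, and*
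$$
P_t^*=RP_tR.\tag{4}
$$
*Existence, uniqueness and stationarity also hold for the solvent alone, under $\bar\mu$.*

Let $L$ be the generator of $P_t$ and $\mathcal E(u)=-\langle u,Lu\rangle$. For a unit vector $e$, put $h=e\cdot V$ and $u_\lambda=(\lambda-L)^{-1}h$. The resolvent method approximates $e\cdot X_t=\int_0^t h(\omega_s)ds$ by a martingale, provided that
$$
\lambda\|u_\lambda\|_2^2\to0,\qquad \mathcal E(u_\lambda-u_{\lambda'})\to0\qquad\text{as }\lambda,\lambda'\to0.\tag{5}
$$
When every particle is thermostatted, the Gaussian Poincaré inequality bounds $\|u-Ru\|_2^2$ by a multiple of $\mathcal E(u)$. For (1), it only controls $u-\Pi u$, where
$$
\Pi u=E_\nu[u\mid V,\eta]
$$
averages out the solvent velocities. This says nothing about $h$, because $\Pi h=h$.

### 2.2 Main results

**Theorem 1.** *Suppose that Assumption 1 holds, $X_0=0$, and $\omega_0$ has law $\nu$. There is a positive definite matrix $D$ with the following properties.*

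*(i) As $n\to\infty$, the processes $(n^{-1/2}X_{nt})_{t\ge0}$ converge in law, in the topology of locally uniform convergence, to a Brownian motion with covariance matrix $2D$. Moreover, $t^{-1}E[X_t\otimes X_t]\to2D$.*

*(ii) For a constant $C$ independent of $\gamma$,*
$$
C^{-1}(\gamma+\gamma^{-1})^{-1}I\ \le\ D\ \le\ C(\gamma+\gamma^{-1})I.\tag{6}
$$

The condition $\phi\not\equiv0$ is necessary, since otherwise the tracer moves on a straight line. No sign, symmetry or smallness condition is placed on $\phi$. The case $d=1$ is included because bounded potentials allow particles to pass one another.

The proof rests on the next result. For $u\in L^2(\nu)$, define
$$
\varepsilon(u)=\|u-\Pi u\|_2+\sup_{0\le t\le1}\big(E|u(\omega_t)-u(\omega_0)|^2\big)^{1/2}.
$$

**Theorem 2.** *Under Assumption 1, there is a constant $C$ such that*
$$
\|u-Ru\|_{4/3}\le C\,\varepsilon(u)\qquad\text{for all }u\in L^2(\nu).\tag{7}
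$$

Thus a function that varies little along the dynamics, and depends little on the solvent velocities, is nearly even in the tracer velocity. The loss of integrability in (7) is harmless. In the proof of (5), the odd part is paired with $\lambda u_\lambda$, which tends to zero in every $L^p$ with $p<\infty$.

## 3 Outline of the analysis

Call $F(V,\xi)$ *smooth local* if it depends only on $V$ and the particles in a compact subset of some ball $B$, it is smooth in their coordinates, and each derivative is bounded by
$$
Ce^{CN(B)}\Big(1+|V|+\sum_{y_j\in B}|v_j|\Big)^C.
$$
The constant may depend on the order of the derivative, and order zero is included. Such a bound belongs to every $L^p$ with $p<\infty$. By Itô's formula and (4),
$$
LF=(A+\gamma S)F,\qquad L^*F=(-A+\gamma S)F,
$$
where
$$
\begin{aligned}
S&=\sum_j(\Delta_{v_j}-v_j\cdot\nabla_{v_j}),\\
A&=A_0+\sum_j\big(v_j\cdot\nabla_{y_j}-\nabla U(y_j|\eta\setminus y_j)\cdot\nabla_{v_j}\big),\\
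A_0&=-V\cdot\sum_j\nabla_{y_j}+M^{-1}\sum_j\nabla\phi(y_j)\cdot\nabla_V .
\end{aligned}
$$
Let $\mathcal D$ consist of the limits of smooth local $F_n$ for which $F_n$, $AF_n$ and $SF_n$ converge in every $L^p$ with $p<\infty$. Since generators are closed and $\Pi S=0$,
$$
\Pi LF=\Pi AF=-\Pi L^*F\qquad\text{for }F\in\mathcal D.\tag{8}
$$

**Step 1. Bounding the dependence on the solvent velocities.** This is the only information that the noise provides directly.

**Lemma 1.** *For every $k$ in a dense subspace of $(1-\Pi)L^2$, there is a smooth local $G$ with $k=-\gamma SG$ and $\mathcal E(G)\le\|k\|_2^2/\gamma$. Moreover,*
$$
\gamma\|u-\Pi u\|_2^2\le\mathcal E(u)\qquad\text{for }u\in\operatorname{Dom}(L).\tag{9}
$$

**Step 2. Constructing test functions.** By (8) and (9), $\langle u,\Pi AF\rangle$ is controlled by $\mathcal E(u)$ and $Lu$. We therefore identify functions in the range of $\Pi A$. Test functions linear in the velocities are a familiar device in hypocoercivity (Dolbeault, Mouhot & Schmeiser, 2015). Here they are combined with a second construction that reaches the tracer velocity.

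Call $a(y,\eta,V)$ *admissible* if it vanishes for $y$ outside a fixed ball, is polynomial in $V$, and is smooth local, with the bounds also holding for derivatives in $y$. Define
$$
Ja=\sum_{y\in\eta}e^{U(y|\eta\setminus y)}a(y,\eta\setminus y,V),\qquad \bar a=\int a\,dy.
$$

**Lemma 2.** *Let $a$ be admissible.*

*(i) If $\bar a=0$, then $Ja=\Pi AF$ for a smooth local $F$ that is linear in the solvent velocities.*

*(ii) Suppose that $a$ does not depend on $V$. For every polynomial $k(V)$ and index $i$, there is a smooth local $F$ such that*
$$
\Pi AF=(M^{-1}\partial_ik-V_ik)\,Ja,\qquad E_\nu[F\mid V]=0.
$$

**Lemma 3.** *Let $O$ be an open ball. There is a function $\rho(\eta)\ge0$, belonging to every $L^p$ with $p<\infty$ and vanishing when $N(O)=0$, and there are $F_0,F_e,G_e\in\mathcal D$, such that*
$$
\Pi AF_0=1-\rho,\qquad \Pi AF_e=e\cdot V,\qquad \Pi AG_e=0,\qquad \langle G_e,e\cdot V\rangle=c|e|^2 .
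$$
*The functions $F_e,G_e$ are linear in $e$ and independent of $\gamma$. Furthermore, $\omega_t$ is ergodic.*

**Step 3. Steering the tracer with one solvent particle.** There is a point $y_*\in B_r$ at which $H=\nabla^2\phi(y_*)$ is invertible. Indeed, after a change of sign, assume that $\max\phi>0$. For small $p$, the maximum of $\phi(y)-p\cdot y$ on $\overline{B_r}$ is interior. Hence the image of $\nabla\phi$ contains a ball, and Sard's theorem gives $y_*$.

A solvent particle near $y_*$ transmits its noise to the tracer. To measure the disturbance from the others, define
$$
Z(\xi)=E_\xi\int_0^1N_s^4\,ds,
$$
where $N_s$ counts the particles in $B_{2r+2}$ when the solvent evolves alone from $\xi$. By stationarity, $Z$ has all moments under $\bar\mu$.

**Lemma 4.** *There are a ball $O$ centered at $y_*$ and a constant $c\in(0,1)$ with the following property. Let $\xi$ be regular for the solvent alone, and let*
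$$
\omega=(V,\xi\cup(y,v)),\qquad \omega'=(V',\xi\cup(y,v))
$$
*be regular, with $y\in O$. Suppose that*
$$
K\ge1+|v|+|V|+|V'|+Z(\xi),\qquad 0<t\le cK^{-2},\qquad |V-V'|\le ct^{5/2}.
$$
*Then $P_t(\omega,\cdot)$ and $P_t(\omega',\cdot)$ dominate a common measure of mass at least $c$.*

**Step 4. Completing the analysis.** Lemma 4 bounds $u-Ru$ on the event $N(O)\ge1$. The function $F_0$ extends the bound to all states, which proves Theorem 2. A resolvent identity based on (4) then gives (5). The use of velocity parity at this point goes back to the fully thermostatted case (Benabou, 2006). Finally, $F_e$ gives tightness and the upper bound in (6), and $G_e$ gives the lower bound.

## 4 Conclusion

A Newtonian particle of any mass performs a nondegenerate Brownian motion on large scales when it interacts with a thermostatted solvent, however weak the thermostat. The argument uses local properties of the Gibbs measure, ergodicity and time reversal, and needs no decay of correlations. Questions left open include singular potentials, convergence from almost every initial state, and the behavior of $D$ as $\gamma\to0$. We do not claim that either bound in (6) is sharp.

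---

# Supplementary Material

Throughout, $\theta_0=0$. For $n\ge1$, $\theta_n:\mathbb R^d\to[0,1]$ is smooth, equals one on $B_n$, and is positive exactly on $B_{n+1}$. Its derivatives of each order are bounded uniformly in $n$.

## I Technical details in Section 2.1

We prove Proposition 1 by the iteration method used for Hamiltonian systems in equilibrium (see Lanford, 1975). In this section, "particle" includes the tracer.

**Lemma S1.** *Fix $T$, a noise realization, and an initial state with $N(B(x,1))\le C(1+|x|)^\kappa$ for all $x$. Consider two families of paths from this state. Suppose that, in both families, a particle starting at $x$ moves at most $C(\ell+|x|)^\kappa$, and (1) holds for the particles starting in $B_\ell$. If $\ell$ is large, depending on $C$ and $T$, then the positions and velocities of the particles starting in $B_{\ell/2}$ differ by at most $e^{-\sqrt\ell}$ on $[0,T]$.*

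**Proof.** A particle starting in $B_\ell$ interacts only with particles starting within distance $b=C_1\ell^\kappa$ of it. There are at most $C_1\ell^{(d+1)\kappa}$ of these, up to a constant factor. Let $\delta(s,t)$ be the largest difference of positions at time $t$ among particles starting in $B_s$. The noise cancels, and the friction only reduces the kernel $t-t'$. Thus, for $s\le\ell$,
$$
\delta(s,t)\le C_2\ell^{(d+1)\kappa}\int_0^t(t-t')\,\delta(s+b,t')\,dt'.
$$
Iterating $n=\lfloor\ell/(4b)\rfloor$ times gives
$$
\delta(3\ell/4,t)\le C_3\ell^\kappa\,\frac{(C_2\ell^{(d+1)\kappa}T^2)^n}{(2n)!}.
$$
Since $n$ is of order $\ell^{1-\kappa}\ge\ell^{3/4}$ and $(d+1)\kappa<2(1-\kappa)$, this is at most $e^{-2\sqrt\ell}$ for large $\ell$. Integrating the difference of forces once bounds the velocities. $\square$

**Proof of Proposition 1.** Uniqueness follows by letting $\ell\to\infty$ in Lemma S1.

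For existence, use the fixed frame and the $\sigma$-finite measure
$$
\mathfrak m=e^{-M|V|^2/2-\sum_j\phi(x_j-X)}\,dX\,dV\,\bar\mu(d\xi).
$$
In the tracer frame, $\mathfrak m$ is a multiple of $dX\otimes\nu$. The required bound on $N(B(x,1))$ holds almost everywhere by the Borel–Cantelli lemma.

Define the $n$th approximate system by replacing, for every particle, $\dot x=v$ with $\dot x=\theta_n(x)v$, and its conservative force $f$ with $\theta_n(x)f+\nabla\theta_n(x)$. Particles outside $B_{n+1}$ keep their positions, and particles inside stay inside. Given the outside positions and the number inside, this is a finite system with smooth coefficients of linear growth.

Its generator is the sum of $\gamma S$ and a vector field reversed by $R$. The vector field preserves the conditional Gibbs density, since each particle contributes
$$
\nabla\theta_n\cdot v+\theta_n v\cdot f-v\cdot(\theta_nf+\nabla\theta_n)=0
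$$
to its weighted divergence. The flow of this field and the Ornstein–Uhlenbeck semigroup both satisfy (4). By Trotter splitting, the approximate semigroup $P_t^{(n)}$ preserves $\mathfrak m$, and
$$
\int g\,P_t^{(n)}g'\,d\mathfrak m=\int(Rg')\,P_t^{(n)}Rg\,d\mathfrak m.\tag{S1}
$$

By this invariance, for each $p$,
$$
\int_{X\in B_{n+1}}E\int_0^T\Big(|V|^p+\sum_{x_j\in B_{n+1}}|v_j|^p\Big)dt\,d\mathfrak m\le C_{p,T}\,n^{2d}.
$$
Take $p\kappa>2d+1$. For almost every state and noise, the Borel–Cantelli lemma shows that, for all large $n$, no particle in the $n$th system moves more than $n^\kappa$ on $[0,T]$.

Apply Lemma S1 to systems $n$ and $n+1$, with $\ell=n/2$. The errors are summable, so all paths converge uniformly. Comparing a particle starting at $x$ with the system of index about $4|x|$ shows that the limit is tame. Particles starting in $B_{n/4}$ are close to their limits, and the others move at most $n^\kappa$. Hence only a fixed finite set of particles visits a given ball, for all large $n$. The limit therefore solves (1).

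Identity (S1) passes to the limit for bounded continuous local $g,g'$ with compact support in $X$. It then holds for all nonnegative measurable $g,g'$. By uniqueness, the solution is covariant under translations, and regularity is translation invariant.

Take $g=\alpha(X)g_0(\omega)$ with $\int\alpha=1$, and $g'=g_0'(\omega)$. This gives (4), and $g_0=1$ gives stationarity. The Markov property follows from uniqueness and stationarity. Strong continuity follows from continuity of paths and density of bounded continuous local functions. The same proof, without the tracer, applies to the solvent alone. $\square$

## II Technical details in Section 3

### II.1 Proofs of Lemmas 1 and 2

**Proof of Lemma 1.** Let $\mathcal C$ be the algebra generated by the constants and the components of
$$
V,\qquad \sum_j\chi(y_j),\qquad \sum_j\chi(y_j)v_j,\qquad \chi\in C_c^\infty(\mathbb R^d).
$$
These variables have exponential moments and generate the $\sigma$-field. Hence $\mathcal C$ is dense in $L^2$.

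The operator $S$ preserves $\mathcal C$. Each $k\in\mathcal C$ has bounded degree in the solvent velocities, so it is a finite orthogonal sum $\sum_{n\ge0}k_n$ with $Sk_n=-nk_n$ and $k_0=\Pi k$. Each $k_n$ is a polynomial in $S$ applied to $k$, and so lies in $\mathcal C$. If $k_0=0$, then $G=\sum_{n\ge1}k_n/(\gamma n)$ has the stated properties.

The symmetric bilinear form associated with $\mathcal E$ is nonnegative on $\operatorname{Dom}(L)$, and
$$
\mathcal E(u,G)=-\tfrac12\langle u,(L+L^*)G\rangle=\langle u,k\rangle.
$$
The Cauchy–Schwarz inequality gives $\langle u,k\rangle^2\le\mathcal E(u)\|k\|_2^2/\gamma$. Taking the supremum over $k$ proves (9). $\square$

**Proof of Lemma 2.** For (i), suppose that $a$ is supported in $y\in[-n,n]^d$, with $n\ge1$. Fix $\chi\in C_c^\infty(-1,1)$ of integral one, and put $T_ia=\chi(y^i)\int a\,dy^i$. Define
$$
b_i=\int_{-\infty}^{y^i}(1-T_i)T_{i-1}\cdots T_1a\;dy^i .
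$$
Since $T_d\cdots T_1a=0$, we have $\operatorname{div}_yb=a$. The field $b$ is supported in the same cube. It depends linearly on $a$, with a loss of at most $Cn^d$ in each $C^m$ norm. Set
$$
F=\sum_je^{U(y_j|\eta\setminus y_j)}\,b(y_j,\eta\setminus y_j,V)\cdot v_j .
$$
The average $\Pi$ removes all terms of $AF$ that are linear in the solvent velocities or involve two different ones. The two remaining terms containing $\nabla U$ cancel. Thus $\Pi AF=J(\operatorname{div}_yb)=Ja$.

For (ii), the matrix $\Gamma=\int\nabla\phi\otimes\nabla\phi\,dy$ is positive definite, because $\phi$ is nonzero and compactly supported. Let $\chi_i=(\Gamma^{-1}\nabla\phi)_i$. Then
$$
\int\chi_i\,dy=0,\qquad \int\chi_i\,\partial_l\phi\,dy=\delta_{il}.
$$
Take $F'=k(V)J(\chi_i\bar a)$. Translating all solvent particles together changes $U(y|\eta\setminus y)$ only through $\phi(y)$. Therefore
$$
\Pi AF'=A_0F'=J\Big[\chi_i\bar a\,\nabla\phi\cdot(M^{-1}\nabla k-Vk)-k\bar a\,V\cdot\nabla\chi_i+\chi_iA_0(k\bar a)\Big].
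$$
The expression in brackets has $y$-integral $(M^{-1}\partial_ik-V_ik)\bar a$. By (i), adding a function linear in the solvent velocities to $F'$ gives the required value of $\Pi AF$. The added function has zero conditional mean given $V$. So does $F'$, by (3) and $\int\chi_i=0$. $\square$

### II.2 Proof of Lemma 3

First, we decompose the constant function. Put $g_n=\prod_{y\in\eta}(1-\theta_n(y))$. Then $g_0=1$, and $g_n-g_{n+1}=Ja_n$ with
$$
a_n(y,\eta)=e^{-U(y|\eta)}(\theta_{n+1}-\theta_n)(y)\int_0^1\prod_{x\in\eta}\big(1-(1-s)\theta_n(x)-s\theta_{n+1}(x)\big)\,ds.
$$
Each $a_n$ is admissible and nonnegative, and it vanishes unless $N(B_n)=0$.

A large ball of radius $n/2$ contains $m\ge cn^d$ unit balls at distance greater than $r$ from each other and from its complement. Configurations with at most one particle in each unit ball, and none elsewhere, have zero $\psi$-energy. Hence the large ball is empty with $\mu$-probability at most $(1+z|B_1|)^{-m}$. Since $B_n$ contains two disjoint balls of radius $n/2$, the Cauchy–Schwarz inequality gives
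$$
\nu(N(B_n)\le1)\le Ce^{-cn^d}.\tag{S2}
$$
In particular, $\sum_{n\ge0}Ja_n=1$ almost surely.

Second, we construct the test functions. Fix a smooth probability density $\chi$ with compact support in $O$, and set $\rho=\sum_nJ(\chi\bar a_n)$. To obtain $F_0$, apply Lemma 2(i) to $a_n-\chi\bar a_n$ and sum over $n$. To obtain $F_e$, apply Lemma 2(ii) to $a_n$ with the constant polynomial $k=-e_i$, and sum over $i$ and $n$.

We check convergence of these series. By the formulas in Lemma 2, each $n$th term and its images under $A$ and $S$ vanish unless $N(B_n)\le1$. They are bounded by
$$
C\Big(1+n+|V|+\sum_{y_j\in B_{C(n+1)}}(1+|v_j|)\Big)^C\exp\Big(C\sup_{|x|\le C(n+1)}N(B(x,r))\Big),
$$
with $C$ independent of $n$. Cover the region by $O(n^d)$ unit balls and use Assumption 1. Every $L^p$ norm of this bound then grows at most polynomially in $n$. By (S2) and Hölder's inequality, the series converge in the required sense.

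For $G_e$, let $k=e\cdot V$ and compute
$$
\Pi A(ke^\Phi)=\sum_i(M^{-1}\partial_ik-V_ik)\,e^\Phi\sum_{y\in\eta}\partial_i\phi(y).
$$
Here $e^\Phi\sum_y\partial_i\phi(y)=Ja^{(i)}$ for the admissible function
$$
a^{(i)}(y,\eta)=e^{-U(y|\eta)+\phi(y)+\Phi(\eta)}\partial_i\phi(y).
$$
Subtract from $ke^\Phi$ the functions supplied by Lemma 2(ii), and call the result $G_e$. Then $\Pi AG_e=0$. The subtracted functions are orthogonal to $e\cdot V$, so $\langle G_e,e\cdot V\rangle=M^{-1}|e|^2E_\nu e^\Phi$.

Third, we prove ergodicity. Let $f$ be bounded with $Lf=0$. Then $f=\Pi f$ by (9), and $\langle f,\Pi AF\rangle=0$ for all $F\in\mathcal D$ by (8).

Let $g\in\mathcal C$ depend only on positions. Apply Lemma 2(ii) to $a_n(y,\eta)g(\eta\cup y)$ and sum over $n$. This gives
$$
\langle f,(M^{-1}\partial_ik-V_ik)\,g\rangle=0.
$$
The functions $M^{-1}\partial_ik-V_ik$ span the mean-zero polynomials in $V$. By density, $f$ depends only on $\eta$.

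Next take $F=V_ie^\Phi g$. The average of $\Pi AF$ over $V$ is $-M^{-1}e^\Phi\sum_j\partial_{y_j^i}g$. Hence
$$
E_\mu\Big[f\sum_j\partial_{y_j^i}g\Big]=0.
$$
Applying this to translates of $g$ shows that $E_\mu[f(\eta)g(\eta+x)]$ is constant in $x$. Thus $f$ is translation invariant, and it is constant by Assumption 1. $\square$

### II.3 Proof of Lemma 4

Call $(y,v)$ the helper. We first prove the claim for a reference system and then change measure. The powers of $t$ below are the usual scales for noise passing through a chain of integrators (see Delarue & Menozzi, 2010). Write $O=B(y_*,r_0)$, with $r_0\le1/4$. We choose $r_0$ first and $c$ afterwards. Constants $C$ do not depend on either choice.

**The reference system.** Let $\xi$ evolve as the solvent alone. Independently, let the helper move by
$$
\dot x(s)=v+\sqrt{2\gamma}\,W(s),\qquad x(0)=y.
$$
Let the tracer obey Newton's equation in the field of all these particles, without acting on them. We use the same solvent and helper paths for both initial velocities.

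For a path $w$ on $[0,1]$, put $\mathcal Iw(s)=\int_0^sw$ and
$$
\Lambda w=\sqrt{2\gamma}\,\big(w(1),\ \mathcal Iw(1),\ M^{-1}H\mathcal I^2w(1),\ M^{-1}H\mathcal I^3w(1)\big).
$$
Since $H$ is invertible, $\Lambda$ maps the Cameron–Martin space onto $\mathbb R^{4d}$. Choose orthonormal $w_1,\dots,w_{4d}$ on whose span it is bijective, and regard its restriction as an invertible matrix, still denoted by $\Lambda$. Decompose
$$
t^{-1/2}W(ts)=\beta(s)+\sum_i\zeta_iw_i(s),\qquad 0\le s\le1.
$$
Here $\zeta$ is standard Gaussian and independent of the centered Gaussian path $\beta$. Consider the event
$$
\mathcal A=\Big\{\int_0^1N_s^4\,ds\le2K\Big\}\cap\{\|\beta\|_\infty\le1\}\cap\{|\zeta|\le1\}.
$$
The three events are independent. The first has probability at least $1/2$, and the other two have fixed positive probabilities. On $\mathcal A$,
$$
\int_0^t\big((1+N_s)^2+|\dot x(s)|^2\big)ds\le C\big(tK^2+\sqrt{Kt}\big)\le C\sqrt c.\tag{S3}
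$$
While the tracer is in $B_1$, its force is at most $C(1+N_s)$. Hence, for small $c$, the tracer and the helper each move at most $r_0$ during $[0,t]$. This holds for every initial tracer velocity on the segment from $V$ to $V'$.

**Overlap for the reference system.** Fix the solvent paths and $\beta$ in their respective events. For $|\zeta|\le1$, define
$$
\Psi_V(\zeta)=\big(t^{-1/2}\dot x(t),\ t^{-3/2}x(t),\ t^{-5/2}\dot X(t),\ t^{-7/2}X(t)\big).
$$
A unit variation of $\zeta$, with associated path $w$, gives $\delta x(ts)=\sqrt{2\gamma}\,t^{3/2}\mathcal Iw(s)$ and
$$
M\,\delta\ddot X=\nabla^2\phi(x-X)\,\delta x-Q(s)\,\delta X,\qquad |Q(s)|\le C(1+N_s),\tag{S4}
$$
with zero initial data. By (S3), $|\delta X|\le Ct^{7/2}$. The term containing $Q$ therefore contributes $O(t^{7/2})$ to $\delta\dot X(t)$ and $O(t^{9/2})$ to $\delta X(t)$. Also, $\nabla^2\phi(x-X)=H+O(r_0)$. Consequently, for small $r_0$ and $c$,
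$$
\|\nabla\Psi_V-\Lambda\|\le C(r_0+t)\le\sigma:=\frac1{2\|\Lambda^{-1}\|}.
$$
By the contraction mapping theorem, $\Psi_V$ is injective on the unit ball and its image contains $B(\Psi_V(0),\sigma)$. Its Jacobian is bounded. The same holds for $V'$.

A variation of the initial velocity solves (S4) with $\delta x=0$, $\delta X(0)=0$ and $\delta\dot X(0)=\delta V$. Hence
$$
|\Psi_V(0)-\Psi_{V'}(0)|\le Ct^{-5/2}|V-V'|\le\sigma/2
$$
for small $c$. The conditional laws of $\Psi_V(\zeta)$ and $\Psi_{V'}(\zeta)$, restricted to $|\zeta|\le1$, thus dominate a fixed multiple of Lebesgue measure on a common ball of radius $\sigma/2$.

All other particles have identical endpoints in the two systems. After integration over their paths and $\beta$, the two laws of the full state at time $t$, restricted to $\mathcal A$, have a common part of mass at least $c_0>0$. The constant $c_0$ does not depend on $c$.

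**Restoring the forces.** Compared with (1), the reference system lacks the drifts
$$
\begin{aligned}
b_0&=-\gamma\dot x-\nabla\phi(x-X)-\sum_k\nabla\psi(x-x_k)&&\text{on the helper},\\
b_k&=-\nabla\phi(x_k-X)-\nabla\psi(x_k-x)&&\text{on particle }k.
\end{aligned}
$$
All of these act on velocities that carry noise. By (S3), $\int_0^t\sum_{k\ge0}|b_k|^2ds\le C_1\sqrt c$ on $\mathcal A$.

Stop when this integral reaches $2C_1\sqrt c$, when the tracer leaves $B_1$, or when the helper leaves $B(y_*,1)$. Girsanov's theorem inserts the drifts up to this stopping time. By Pinsker's inequality, it changes the path law by at most $Cc^{1/4}$ in total variation.

On $\mathcal A$, no stopping occurs before $t$. The paths then form a tame solution of (1) for the new Brownian motions, so by uniqueness they coincide with the true solution. The two true laws at time $t$ therefore have a common part of mass at least $c_0-Cc^{1/4}$. This exceeds $c$ when $c$ is small. Passing to the tracer frame preserves the bound. $\square$

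## III Proofs of the main results

### III.1 Proof of Theorem 2

Write $\varepsilon=\varepsilon(u)$ and $w=|u-Ru|$. Let $O$ be the ball in Lemma 4. Fix a Borel version of $u$, and define
$$
q(\omega)^2=\int_0^1E_\omega|u(\omega_t)-u(\omega)|^2\,dt,
$$
so that $\|q\|_2\le\varepsilon$.

First, we bound $w$ where $N(O)\ge1$. For states as in Lemma 4, integration against the common measure gives
$$
c|u(\omega)-u(\omega')|^2\le2E_\omega|u(\omega_t)-u(\omega)|^2+2E_{\omega'}|u(\omega_t)-u(\omega')|^2.
$$
Averaging over $t\in[cK^{-2}/2,cK^{-2}]$ yields
$$
|u(\omega)-u(\omega')|\le CK\big(q(\omega)+q(\omega')\big)\quad\text{if }|V-V'|\le\delta:=c_1K^{-5},\tag{S5}
$$
where $c_1\in(0,1)$ is fixed.

Now let $\xi$ denote the whole solvent state, with $N(O)\ge1$, and put
$$
K_0(\xi)=\sum_{j:\,y_j\in O}\big(3+|v_j|+Z(\xi\setminus(y_j,v_j))\big),\qquad K=K_0+2|V|.
$$
By (3), the states with one particle removed are almost surely regular for the solvent alone, and $K_0$ has all moments. By Fubini's theorem, for almost every $\xi$, the state $(V',\xi)$ is regular for almost every $V'$.

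Join $V$ to $-V$ by at most $CK/\delta$ balls of radius $\delta/4$, centered on the segment between them, with successive centers at most $\delta/2$ apart. Apply (S5) along points chosen uniformly in these balls, and average over the points. Let $\bar q(\xi)^2=E_\nu[q^2\mid\xi]$. The Cauchy–Schwarz inequality bounds the average of $q(\cdot,\xi)$ over each ball by
$$
C\delta^{-d/2}e^{M(|V|+1)^2/4}\,\bar q(\xi).
$$
Consequently,
$$
|u(V,\xi)-u(-V,\xi)|\le CK\big(q(V,\xi)+q(-V,\xi)\big)+CK^{7+5d/2}e^{M(|V|+1)^2/4}\,\bar q(\xi).
$$

The $L^{3/2}$ norm of the first term is at most $C\|K\|_6\|q\|_2$. For the second, use $K\le K_0(1+2|V|)$ and the independence of $V$ and $\xi$. The integral over $V$ is finite because $3/8<1/2$. The integral over $\xi$ is handled by Hölder's inequality as before.

Finally, $u(-V,\xi)$ and $Ru(V,\xi)$ differ only by reversal of the solvent velocities. Their difference has $L^2$ norm at most $2\|u-\Pi u\|_2$. We conclude that
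$$
\|w\,\mathbf 1_{N(O)\ge1}\|_{3/2}\le C\varepsilon.\tag{S6}
$$

Second, we remove the restriction. Let $(\omega,\omega')$ be either $(\omega_0,\omega_t)$ with $t\le1$, or a sample from $\nu$ together with a copy whose solvent velocities are resampled. In both cases $(R\omega',R\omega)$ has the same law as $(\omega,\omega')$. Hence $w(\omega)-w(\omega')$ has $L^2$ norm at most $C\varepsilon$.

Put $f=w^{4/3}\in L^{3/2}$. Since
$$
|f(\omega)-f(\omega')|\le\tfrac43\big(w(\omega)^{1/3}+w(\omega')^{1/3}\big)|w(\omega)-w(\omega')|,
$$
Hölder's and Jensen's inequalities give
$$
\|f-\Pi f\|_{4/3}+\sup_{t\le1}\|P_tf-f\|_{4/3}\le C\varepsilon\|w\|_{4/3}^{1/3}.\tag{S7}
$$
The function $\bar f=\int_0^1P_tf\,dt$ satisfies $L\bar f=P_1f-f$ in $L^{3/2}$. By Lemma 3 and (8),
$$
\langle f,1-\rho\rangle=-\langle\Pi f,L^*F_0\rangle=\langle\bar f-\Pi f,L^*F_0\rangle-\langle P_1f-f,F_0\rangle.
$$
Both $F_0$ and $L^*F_0$ lie in $L^4$, so (S7) bounds the right side. By (S6),
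$$
\langle f,\rho\rangle\le\|w\mathbf 1_{N(O)\ge1}\|_{3/2}^{4/3}\,\|\rho\|_9\le C\varepsilon^{4/3}.
$$
Therefore
$$
\|w\|_{4/3}^{4/3}\le C\varepsilon^{4/3}+C\varepsilon\|w\|_{4/3}^{1/3}.
$$
The left side is finite because $u\in L^2$. Young's inequality now gives (7). $\square$

### III.2 Proof of Theorem 1

We use two standard facts (Komorowski, Landim & Olla, 2012, Chapter 2). For $u\in\operatorname{Dom}(L)$, the process
$$
Y_t^u=u(\omega_t)-u(\omega_0)-\int_0^tLu(\omega_s)\,ds
$$
is a martingale with $E|Y_t^u|^2=2t\,\mathcal E(u)$. Also, a square-integrable martingale additive functional $Y$ of a stationary ergodic Markov process converges under diffusive scaling to a Brownian motion with covariance $E[Y_1\otimes Y_1]$.

**Uniform bounds.** Fix a unit vector $e$. Let $h$ and $u_\lambda$ be as in Section 2.1, and put
$$
m(\lambda)=\langle h,u_\lambda\rangle=\lambda\|u_\lambda\|_2^2+\mathcal E(u_\lambda).
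$$
We have $\|\lambda u_\lambda\|_p\le\|h\|_p$ for all finite $p$, and hence $\|Lu_\lambda\|_2\le2\|h\|_2$. By Lemma 3, (8) and (9),
$$
m(\lambda)=-\langle Lu_\lambda,F_e\rangle+\langle u_\lambda-\Pi u_\lambda,L^*F_e\rangle\le C+C(1+\gamma)\sqrt{m(\lambda)/\gamma},
$$
with $C$ independent of $\lambda$ and $\gamma$. Thus
$$
0\le m(\lambda)\le C(\gamma+\gamma^{-1}).\tag{S8}
$$

For fixed $\gamma$, the martingale decomposition and (9) now show that $\varepsilon(u_\lambda)$ is bounded in $\lambda$. By Theorem 2,
$$
\sup_{\lambda>0}\|u_\lambda-Ru_\lambda\|_{4/3}<\infty.\tag{S9}
$$
By ergodicity, $\lambda u_\lambda\to E_\nu h=0$ in $L^2$. Interpolation with the $L^8$ bound gives
$$
\|\lambda u_\lambda\|_4\to0.\tag{S10}
$$

**Martingale approximation.** Since $Rh=-h$, identity (4) gives $(\lambda'-L^*)Ru_{\lambda'}=-h$. Pairing the equation for $u_\lambda$ with $Ru_{\lambda'}$, we obtain
$$
(\lambda-\lambda')\langle u_\lambda,Ru_{\lambda'}\rangle=m(\lambda)-m(\lambda').
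$$
Subtracting the two resolvent equations gives
$$
\mathcal E(u_\lambda-u_{\lambda'})+\lambda\|u_\lambda\|_2^2+\lambda'\|u_{\lambda'}\|_2^2=(\lambda+\lambda')\langle u_\lambda,u_{\lambda'}\rangle.\tag{S11}
$$
For $\lambda'\le\lambda/2$, the right side of (S11) equals
$$
\frac{\lambda+\lambda'}{\lambda-\lambda'}\big(m(\lambda)-m(\lambda')\big)+(\lambda+\lambda')\langle u_\lambda,u_{\lambda'}-Ru_{\lambda'}\rangle.\tag{S12}
$$
The fraction lies in $[1,3]$. By (S9), the last term is at most $C\|\lambda u_\lambda\|_4$ in absolute value. Since (S11) is nonnegative,
$$
m(\lambda')\le m(\lambda)+C\|\lambda u_\lambda\|_4 .
$$
Let $\lambda'\to0$ and then $\lambda\to0$. By (S10), $\limsup m\le\liminf m$, so $m(\lambda)$ has a finite limit $m(0)$.

It follows that (S12) tends to zero as $\lambda\to0$, uniformly in $\lambda'\le\lambda/2$. Together with the triangle inequality for $\mathcal E^{1/2}$, this proves (5).

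The martingales $Y^{u_\lambda}$ therefore converge in $L^2$ to a martingale additive functional $Y$ with $E|Y_t|^2=2t\,m(0)$. Moreover,
$$
e\cdot X_t=Y_t^{u_\lambda}+u_\lambda(\omega_0)-u_\lambda(\omega_t)+\lambda\int_0^tu_\lambda(\omega_s)\,ds.
$$
Taking $\lambda=1/t$ and using (5) gives $E|e\cdot X_t-Y_t|^2=o(t)$. The martingale $Y$ is linear in $e$, so $m(0)=e\cdot De$ for a symmetric matrix $D$. Convergence of the covariance and of the finite-dimensional distributions follows.

**Bounds on $D$.** The upper bound in (6) follows from (S8). For the lower bound, Lemma 3 and (8) give
$$
c=\langle h,G_e\rangle=\langle\lambda u_\lambda,G_e\rangle-\langle u_\lambda-\Pi u_\lambda,L^*G_e\rangle.
$$
Letting $\lambda\to0$ and using (9), we obtain
$$
c\le C(1+\gamma)\sqrt{m(0)/\gamma}.
$$
Both constants are independent of $\gamma$ and $e$. This proves the lower bound in (6).

**Tightness.** By Lemma 3, $h=LF_e+k$ with $k\in(1-\Pi)L^2$. The contribution of the first term is
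$$
\int_0^tLF_e(\omega_s)\,ds=F_e(\omega_t)-F_e(\omega_0)-Y_t^{F_e}.
$$
By this identity and Doob's inequality, the continuous version of $F_e(\omega_t)$ has a square-integrable supremum on $[0,1]$. Stationarity then gives $T^{-1/2}\sup_{t\le T}|F_e(\omega_t)|\to0$ in probability. Hence this contribution is tight under diffusive scaling.

For $k$, we use the forward–backward decomposition of Lyons and Zheng (1988). Suppose first that $k=-\gamma SG$ as in Lemma 1. The reversed process $\omega_{T-t}$ is stationary and ergodic, with generator $L^*$. Let $\widehat Y^G$ be its martingale associated with $G$. Then
$$
2\int_0^tk(\omega_s)\,ds=Y_t^G+\widehat Y_T^G-\widehat Y_{T-t}^G,\qquad 0\le t\le T.
$$
Both martingales are tight under diffusive scaling, and so is the integral. Doob's inequality also gives
$$
E\sup_{t\le T}\Big|\int_0^tk(\omega_s)\,ds\Big|^2\le CT\gamma^{-1}\|k\|_2^2 .
$$
By density, this bound holds for every $k\in(1-\Pi)L^2$, and tightness extends to all such $k$.

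Thus $n^{-1/2}X_{n\,\cdot}$ is tight. Together with convergence of the finite-dimensional distributions, this completes the proof. $\square$
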